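# Motion of normal-superconducting interfaces by surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time-dependent Ginzburg–Landau equations for a two-dimensional type I superconductor in the large domain limit, on the time scale on which surface tension moves the boundary of the normal phase. For every $\kappa<1/\sqrt2$ we prove convergence, with a rate, to the one-phase Mullins–Sekerka problem, for as long as that problem has a smooth solution. We also show that the magnetic field obeys the Gibbs–Thomson law which Chapman and Dorsey found by formal asymptotics. The fields are periodic, and no symmetry, monotonicity or restriction on the topology of the phases is assumed.

**Contents.** 1. Introduction. 2. The Transition Layer. 3. Agmon Estimates. 4. The Stress Tensor. 5. Time-Dependent Analysis.

## 1 Introduction

The subject of this paper is the Ginzburg–Landau system

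$$c\epsilon^3D_t\psi-\epsilon^2\nabla_A^2\psi=\kappa^2(1-|\psi|^2)\psi ,\tag{1.1a}$$

$$\epsilon(\partial_tA+\nabla\phi)+\operatorname{curl}(B-\epsilon h)=\operatorname{Im}(\bar\psi\nabla_A\psi),\tag{1.1b}$$

on $[0,T]\times\Omega$, where $\Omega=\mathbb R^2/\mathbb Z^2$ and

$$\nabla_A=(D_1,D_2)=\nabla-i\epsilon^{-2}A,\qquad D_t=\partial_t+i\epsilon^{-2}\phi,\qquad B=\operatorname{curl}A .$$

The order parameter $\psi$ and the potentials $A,\phi$ are periodic up to gauge transformations, so the total flux may be any multiple of $2\pi\epsilon^2$. The constant $c>0$ is a ratio of relaxation times. The smooth periodic function $h(t,x)$, which may vanish, describes a weak applied field. We write $v^\perp=(-v_2,v_1)$, and $\operatorname{curl}B=-(\nabla B)^\perp$.

The small parameter $\epsilon$ is the penetration depth divided by the size of the sample. After rescaling, (1.1) is the standard system on a torus of side $\epsilon^{-1}$, observed for times of order $\epsilon^{-3}$. The material is of type I:

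$$0<\kappa<\frac1{\sqrt2},\qquad\text{that is,}\qquad \mu:=\frac{\kappa}{\sqrt2}<\frac12 .\tag{1.2}$$

The number $\mu$ is the thermodynamic critical field. We consider smooth solutions with $|\psi|<1$ at $t=0$; the maximum principle preserves this inequality.

Set $\rho=|\psi|$, $u=1-\rho^2$ and $V=\mu^2u^2$. The current of magnetic flux $F$ is the rotated electric field,

$$F^\perp=-(\partial_tA+\nabla\phi),\tag{1.3}$$

and the surface energy is

$$E_\epsilon=\frac1{2\epsilon}\int_\Omega\big(\epsilon^2|\nabla_A\psi|^2+B^2+V-2\mu B\big)\,dx .\tag{1.4}$$

A planar interface is described by the solution of

$$\begin{cases}f_{zz}=g^2f-\kappa^2(1-f^2)f,\qquad g_{zz}=f^2g&\text{on }\mathbb R,\\ (f,g_z)\to(0,-\mu)&\text{as }z\to-\infty,\\ (f,g)\to(1,0)&\text{as }z\to+\infty.\end{cases}\tag{1.5}$$

Its surface tension is

$$\sigma=\int_{\mathbb R}(f_z^2-f^2g^2)\,dz,\tag{1.6}$$

which is positive under (1.2).

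Let $\Omega_n(t)$ denote the normal region, $\chi$ its indicator function and $\Gamma(t)\neq\emptyset$ its boundary. Let $n$ be the outer normal, $v_n$ the normal velocity and $k$ the curvature, positive when $\Omega_n$ is a disc. The one-phase Mullins–Sekerka problem, also called Hele-Shaw flow with surface tension, is

$$\Delta(p-h)=0\ \text{ in }\Omega_n(t),\qquad \mu p=\sigma k\ \text{ and }\ \mu v_n=-\partial_n(p-h)\ \text{ on }\Gamma(t).\tag{1.7}$$

Here $\mu+\epsilon p$ is the field in the normal region. The first boundary condition is the Gibbs–Thomson law, and the second expresses conservation of flux. For the local existence theory of problems of this type see [15].

The classical model for the destruction of type I superconductivity is a Stefan problem in which $B=\mu$ on the interface [19, 9]. Chapman [7] and Dorsey [13] derived it from the Ginzburg–Landau equations by matched asymptotics. They also found the corrections to the boundary condition due to the curvature and the velocity of the interface. When the field stays within $O(\epsilon)$ of $\mu$, the curvature term drives the motion and their model reduces to (1.7). Models of this kind are used to describe the shapes of flux domains [14].

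The rigorous theory has not reached the curvature term. Bronsard and Stoth [6] obtained the Stefan problem, without surface tension, for cylindrically symmetric solutions with monotone data. For the static problem on the torus, Cosenza, Goldman and Zilio [12] proved that the energy $\Gamma$-converges to a multiple of the perimeter; see also [11] for small $\kappa$. To our knowledge the Gibbs–Thomson law has not been derived from (1.1) in any geometry. The corresponding theorem for the Cahn–Hilliard equation is due to Alikakos, Bates and Chen [2].

Our first theorem identifies the motion. We measure the preparation of the data by

$$\delta=\epsilon+\|B(0)-\mu\chi(0)\|_2+\big(E_\epsilon(0)-\sigma|\Gamma(0)|\big)_+ .\tag{1.8}$$

**Theorem 1.1.** *Assume (1.2), and let $(\Omega_n,p)$ be a smooth solution of (1.7) on $[0,T]$. There exist positive $C,\beta,\delta_0$ such that every solution of (1.1) with $\delta\le\delta_0$ satisfies*

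$$\sup_{[0,T]}\Big(\|B-\mu\chi\|_2+\big\||\psi|-(1-\chi)\big\|_2+\big|E_\epsilon-\sigma|\Gamma|\big|\Big)+\|F+\chi\nabla(p-h)\|_{L^2((0,T)\times\Omega)}\le C\delta^\beta .\tag{1.9}$$

The second theorem identifies the field to first order in $\epsilon$.

**Theorem 1.2.** *Under the same assumptions, for every smooth $a$ with compact support in $\{(t,x):0<t<T,\ x\in\Omega_n(t)\}$,*

$$\Big|\int_0^T\!\!\int_\Omega\Big(\frac{B-\mu(1-|\psi|^2)}{\epsilon}-p\Big)a\,dx\,dt\Big|\le C_a\delta^\beta .\tag{1.10}$$

Every smooth initial interface can be reached.

**Proposition 1.3.** *For any smooth $\Omega_n(0)$ there are smooth initial data with $|\psi|<1$ for which $\delta\to0$ as $\epsilon\to0$.*

These results stop at the first singular time of (1.7), and $\beta$ decreases exponentially with $T$. Samples with boundary and three-dimensional samples are not treated.

The starting point of the proof is an idea of Almog, Helffer and Pan [3]. They compare the induced field with a harmonic normal field and apply the magnetic lower bound $\|(\nabla-iA)v\|_2^2\ge\int(\operatorname{curl}A)|v|^2$ of [4] to $v=\zeta\psi$. With an exponential weight $\zeta$, this shows that even time-dependent solutions are very small where the normal field is too strong for superconductivity to nucleate.

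In our problem the position of the interface is not known to accuracy $\epsilon$, so we take the weight to be a function of $|\psi|$ itself. One such weight turns $E_\epsilon$ into a sum of squares with the sharp constant $\sigma$. Another gives an Agmon estimate. Together with the equations, they show that the error in the stress tensor is at most $C\mathcal E\log(1/\mathcal E)$, where $\mathcal E$ is the excess energy. The energy alone would give only $\sqrt{\mathcal E}$, which is too weak for a stability argument.

Several other ideas are borrowed. Completing squares goes back to Bogomol'nyi [5], and weights depending on $|\psi|$ were used for non-sharp lower bounds in [11, 12]. The excess energy relative to an extended normal vector follows Jerrard and Smets [18] and Fischer, Laux and Simon [17]; see [16] for the two-phase Mullins–Sekerka problem. The evolution of the $H^{-1}$ distance is computed as in Serfaty's modulated energy method [20], and Lemma 5.2 is in the spirit of [1].

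Section 2 collects the properties of (1.5). Section 3 contains the energy decomposition and the Agmon estimate, and Section 4 the analysis of the stress tensor. The results above are proved in Section 5.

## 2 The Transition Layer

Chapman, Howison, McLeod and Ockendon [8] proved that (1.5) has a solution, unique up to translation, with $0<f<1$, $f_z>0$ and $g>0$. We fix it by $f(0)=1/2$.

Through $\rho=f(z)$ we regard $z$, $g$ and

$$b=-g_z,\qquad m=f_z,\qquad s=\frac{\rho g}{m},\qquad W=V-b^2,\qquad\theta=g+zb\tag{2.1}$$

as functions of $\rho\in(0,1)$. A prime denotes $d/d\rho$. Then

$$z'=\frac1m,\qquad g'=-\frac bm,\qquad b'=-\rho s,\qquad\theta'=-z\rho s .\tag{2.2}$$

Let $L=\log(e/\rho)$ and $\tilde L=\log\big(e/(\rho u)\big)$.

**Lemma 2.1.** *We have $0<s<1$, $0<b<\mu u$ and $W=(1-s^2)m^2$. With $\alpha=\sqrt{1-s^2}$ and $w=\alpha m=\sqrt W$,*

$$w\asymp\rho u,\qquad\alpha^{-2}\asymp L,\qquad|w'|\le C,\tag{2.3}$$

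$$|z|\le C\alpha\tilde L,\qquad|z|\Big(g+\frac m\rho\Big)\le CL,\qquad|\theta|\le Cu,\qquad|\theta'|\le C\alpha .\tag{2.4}$$

*Moreover, $\varphi=zm/\rho$ and $\varphi=zg$ satisfy $|\varphi|+\rho|\varphi'|\le CL$ for $\rho\le1/2$.*

*Proof.* *Step 1: the signs.* Since $g$ is positive and convex and tends to $0$, we have $b>0$. The quantity $m^2+b^2-\rho^2g^2-V$ is a first integral of (1.5), and it vanishes at $+\infty$. This gives $W=(1-s^2)m^2$.

The function $y=\mu u-b$ satisfies $y(0+)=0$ and $y'=\rho(s-2\mu)$. Wherever $y\le0$ we have $W\le0$, hence $s\ge1$ and $y'>0$. So if $y(\rho_0)\le0$, then $y$ is negative and increasing on $(0,\rho_0)$, contradicting $y(0+)=0$. Thus $y>0$ and $s<1$.

*Step 2: the limit $z\to-\infty$.* Here $g\sim\mu|z|$. Since $y\le\rho^2/2$,

$$0<(m/\rho)^2-g^2=W/\rho^2\le1 .$$

Hence $m/\rho\sim g$ and $s\to1$. It follows that

$$W\sim\mu(1-2\mu)\rho^2,\qquad L\sim\mu z^2/2,\qquad\alpha^2=W/m^2\asymp z^{-2}.$$

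*Step 3: the limit $z\to+\infty$.* The positive function $b/g$ solves $(b/g)_z=(b/g)^2-f^2$. It can neither blow up nor change sign, so it tends to $1$. As $b<\mu u$, the first integral gives $m\sim\mu u$. Therefore $(\log u)_z\to-2\mu$ and $(\log b)_z\to-1$. By (1.2), $b/u$, $g/u$ and $s$ decay exponentially in $z$. Also $W\sim\mu^2u^2$ and $z\le C\tilde L$.

All the stated bounds follow from these asymptotics, (2.2), and the formulas

$$W'=-4\mu^2\rho u+2\rho sb,\qquad (zm)'=1+z\rho(g^2-\kappa^2u)/m .\qquad\square$$

Define

$$\Psi(\rho)=\int_0^\rho\alpha w,\qquad\chi_\epsilon=1-\Psi(\rho)/\sigma .\tag{2.5}$$

By (1.6), $\Psi(1)=\sigma$. A Lipschitz function on $[0,1]$ that vanishes at both ends is $O(w)$, so

$$|b-\mu u|+|\chi_\epsilon-u|+|\chi_\epsilon-(1-\rho)|+\chi_\epsilon(1-\chi_\epsilon)\le Cw .\tag{2.6}$$

From now on these functions are evaluated at $\rho=|\psi(t,x)|$.

## 3 Agmon Estimates

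Fix a smooth solution of (1.7) and assume $\delta\le1$. Constants may depend on this solution and on $\kappa,c,h,T$ and the smooth test functions, but not on $\epsilon$ or $(\psi,A,\phi)$.

Let $d$ be the signed distance to $\Gamma(t)$, negative in $\Omega_n(t)$. In each component of $\{d>0\}$ choose a closed square $K_i(t)$ of fixed size, with sides parallel to the axes and a smoothly moving center. Take $r_0\in(0,1/2)$ so small that $d$ is smooth on $\{|d|\le r_0\}$ and $d>r_0$ on the squares. Set

$$\xi=\zeta(d)\nabla d,$$

where $\zeta\in C_c^\infty(-r_0,r_0)$ is even, $\zeta(0)=1$ and $0\le\zeta(d)\le1-d^2$. Then $1-|\xi|\ge d^2$ on $\Omega$.

Write $\langle v_1,v_2\rangle=\operatorname{Re}(\bar v_1v_2)$, and let

$$j=\langle i\psi,\nabla_A\psi\rangle,\qquad P=\epsilon\nabla\rho,\qquad Q=-\epsilon j^\perp/\rho .\tag{3.1}$$

On $\{\psi=0\}$, where $\nabla_A\psi=0$ almost everywhere, we put $P=Q=0$. Thus $\epsilon^2|\nabla_A\psi|^2=|P|^2+|Q|^2$. The traceless stress and the pressure are

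$$S_{kl}=\epsilon^2\Big(\langle D_k\psi,D_l\psi\rangle-\tfrac12|\nabla_A\psi|^2\delta_{kl}\Big),\qquad\Pi=\frac{B^2-V}{2\epsilon}.$$

**Lemma 3.1.** *Solutions of (1.1) satisfy*

$$\partial_tB+\operatorname{div}F=0,\qquad\epsilon\nabla B+\rho Q=-\epsilon^2(F-\nabla h),\tag{3.2}$$

$$\begin{aligned}\epsilon\operatorname{div}(\rho P)&=|P|^2+|Q|^2-\kappa^2\rho^2u+c\epsilon^3\langle\psi,D_t\psi\rangle,\\ \epsilon\operatorname{div}(\rho Q)&=2P\cdot Q-\rho^2B,\\ \epsilon\operatorname{div}(\rho Q^\perp)&=c\epsilon^3\langle i\psi,D_t\psi\rangle,\end{aligned}\tag{3.3}$$

$$\frac{d}{dt}E_\epsilon=-\int F\cdot(F-\nabla h)-c\epsilon^2\|D_t\psi\|_2^2,\tag{3.4}$$

$$\epsilon^{-1}\operatorname{div}S+\nabla\Pi=-B(F-\nabla h)+c\epsilon^2\langle\nabla_A\psi,D_t\psi\rangle,\tag{3.5}$$

$$\rho^2F^\perp=\epsilon^2\big(\partial_tj-2\langle iD_t\psi,\nabla_A\psi\rangle-\nabla\langle i\psi,D_t\psi\rangle\big).\tag{3.6}$$

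*Proof.* The equations (3.2) are the curl of (1.3) and a rewriting of (1.1b). The first and third lines of (3.3) come from multiplying (1.1a) by $\bar\psi$.

For the rest we use $[D_1,D_2]=-i\epsilon^{-2}B$ and $[D_t,D_k]=i\epsilon^{-2}F^\perp_k$. Computing $\operatorname{curl}j$ gives the second line of (3.3), and computing $\partial_tj$ gives (3.6). Finally, summing over $l$,

$$\tfrac12\epsilon^2\partial_t|\nabla_A\psi|^2=\epsilon^2\langle D_l\psi,D_lD_t\psi\rangle+j\cdot F^\perp,$$

$$\partial_l\langle D_k\psi,D_l\psi\rangle=\tfrac12\partial_k|\nabla_A\psi|^2-\epsilon^{-2}Bj_k^\perp+\langle D_k\psi,\nabla_A^2\psi\rangle .$$

Together with (1.1a) and (3.2), these give (3.4) and (3.5). $\square$

For a weight $\varphi(\rho)$ define

$$\begin{aligned}I_1[\varphi]&=(\rho\varphi)'|P|^2+\varphi|Q|^2-\kappa^2\varphi\rho^2u,\\ I_2[\varphi]&=\varphi\rho^2B-(2\varphi+\rho\varphi')P\cdot Q,\\ I_3[\varphi]&=\rho\varphi'\,P\cdot Q^\perp .\end{aligned}\tag{3.7}$$

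Multiplying (3.3) by $a\varphi$, with $a\in C^1(\Omega)$, and integrating by parts yields

$$\Big|\int aI_l[\varphi]\Big|\le C\|\rho\varphi\|_\infty\Big(\epsilon\|\nabla a\|_\infty\big\||P|+|Q|\big\|_1+\epsilon^3\|a\|_\infty\|D_t\psi\|_1\Big).\tag{3.8}$$

The last term is absent for $l=2$. In particular $\int I_2[\varphi]=0$, which is the weighted magnetic lower bound in exact form.

The estimate (3.8) holds for $\varphi\in C^1(0,1)$ if $|\varphi|+\rho|\varphi'|$ is bounded near $0$. To see this, use $\varphi(\max(\rho,\eta))$ and let $\eta\to0$; nothing is needed at $\rho=1$, since $\max\rho<1$. The same argument allows $|\varphi|+\rho|\varphi'|\le CL$ near $0$, provided $L(|P|^2+|Q|^2)$ is integrable. Proposition 3.4 will show that it is.

The deviations from a planar layer with normal $\xi$ are

$$N_1=\alpha P-w\xi,\qquad N_2=Q-sP,\qquad N_3=B-b .$$

**Proposition 3.2.** *We have*

$$\mathcal E:=E_\epsilon-\int\xi\cdot\nabla\Psi=\frac1{2\epsilon}\int\Big(|N_1|^2+|N_2|^2+N_3^2+(1-|\xi|^2)W\Big),\tag{3.9}$$

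$$\mathcal E\ge\int\big(|\nabla\Psi|-\xi\cdot\nabla\Psi\big),\tag{3.10}$$

$$\int\big(|P|^2+|Q|^2+N_3^2+W\big)\le C\epsilon E_\epsilon .\tag{3.11}$$

*Proof.* Take $\varphi=(\mu-b)/\rho^2$, for which $2\varphi+\rho\varphi'=s$. Then $\int(\mu-b)B=\int sP\cdot Q$. Since $B^2+V-2\mu B=N_3^2+W-2(\mu-b)B$, we obtain

$$2\epsilon E_\epsilon=\int\big(\alpha^2|P|^2+W+|N_2|^2+N_3^2\big).$$

As $\epsilon\nabla\Psi=\alpha wP$, this gives (3.9), (3.10) and the bound on $N_3^2+W$.

The choice $\varphi=1$ gives $\int\rho^2B=2\int P\cdot Q$, and so

$$2\epsilon E_\epsilon\ge(1-2\mu)\int(|P|^2+|Q|^2)+\|B-\mu u\|_2^2 .\qquad\square$$

Set

$$\mathcal D=\|F\|_2^2+c\epsilon^2\|D_t\psi\|_2^2,\qquad R(t)=\sqrt\epsilon\,\big(1+\mathcal D(t)^{1/2}\big).$$

**Corollary 3.3.** *We have $E_\epsilon\le C$, $\int_0^T\mathcal D\le C$ and $\int_0^TR\le C\sqrt\epsilon$. Moreover,*

$$\|B-\mu u\|_2+\|B-\mu\chi_\epsilon\|_2+\|B^2-\mu^2\chi_\epsilon\|_1+\|w\|_2\le C\sqrt\epsilon,\tag{3.12}$$

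*and, for every smooth vector field $Z(t,x)$ and $t\le T$,*

$$\Big|\int_0^t\!\!\int(\mu-B)F\cdot Z\Big|\le C\sqrt\epsilon .\tag{3.13}$$

*Proof.* The first bounds follow from (3.4) and $E_\epsilon\ge0$. Then (3.12) follows from (3.11) and (2.6).

For (3.13) write $\mu-B=\mu\rho^2-(B-\mu u)$. The second part is covered by (3.12). For the first, test (3.6) with $Z^\perp$ and integrate by parts in $t$ and $x$. Then use $\|\epsilon\nabla_A\psi\|_2\le C\sqrt\epsilon$ and $\int_0^T\|\epsilon D_t\psi\|_2^2\le C$. $\square$

Once (3.11) is known, the right-hand side of (3.8) is at most $C\epsilon R$.

The next proposition is the Agmon estimate. Its weights grow at least exponentially with the distance from the layer. As in [3], the first step works because the normal field, here close to $\mu$, exceeds the nucleation field $\kappa^2=2\mu^2$.

**Proposition 3.4.** *Let $\gamma=\frac12-\mu$. Then*

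$$\frac1\epsilon\int_{\{\rho>0\}}\Big(\rho^{-\gamma}|Q|^2+(\rho u)^{-\gamma}(|P|^2+W)\Big)\le C(1+R).\tag{3.14}$$

*Proof.* *Step 1: the region $\rho\le1/2$.* Let $\varphi=(\rho^2+\eta^2)^{-\gamma/2}u^2$ with $0<\eta<1$. Then $-\gamma\varphi-4\le\rho\varphi'\le0$ and $\varphi\rho^2\le\rho u$. Set

$$J_1=\int\varphi(|P|^2+|Q|^2),\qquad J_2=\int\varphi\rho^2u .$$

By (3.8) with $l=1$, $a=1$, and by (3.11),

$$(1-\gamma)J_1\le2\mu^2J_2+C\epsilon(1+R).$$

By $\int I_2[\varphi]=0$ and (3.12),

$$\mu J_2\le\int\varphi\rho^2B+\|\rho u\|_2\|B-\mu u\|_2\le J_1+C\epsilon .$$

Since $1-\gamma>2\mu$, both $J_1$ and $J_2$ are at most $C\epsilon(1+R)$. Now let $\eta\to0$.

*Step 2: the region $\rho\ge1/2$.* Apply (3.8) with $l=1$, $a=1$ and $\varphi=u^{1-\gamma}$. This gives

$$\int\rho^2u^{-\gamma}\big(2(1-\gamma)|P|^2+\kappa^2u^2\big)\le\int(|P|^2+|Q|^2)+C\epsilon R .$$

With (3.11) and (2.3), this completes the proof. $\square$

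We shall use (3.14) through the weighted excess

$$\hat{\mathcal E}=\frac1\epsilon\int\hat e,\qquad\hat e=\tilde L\big(|N_1|^2+(1-|\xi|^2)W\big)+L|N_2|^2+N_3^2 .$$

On $\{\psi=0\}$ only the last term is present.

**Corollary 3.5.** *For every $y\in(0,1]$,*

$$\hat{\mathcal E}\le C\big(\mathcal E\log(e/y)+y+R\big).\tag{3.15}$$

*Proof.* For $\lambda>0$ we have $\gamma\log\lambda\le\log(1/y)+y\lambda^\gamma$. Apply this with $\lambda=1/(\rho u)$ and $\lambda=1/\rho$. Then use (3.9), (3.14), $|N_1|^2\le2(|P|^2+W)$ and $|N_2|^2\le2(|P|^2+|Q|^2)$. $\square$

## 4 The Stress Tensor

For a smooth vector field $Z$, let $M$ be the traceless symmetric part of $\nabla Z$, and set

$$\Xi_Z=2M\xi-(\xi\cdot M\xi)\xi .$$

The following proposition is an approximate weak form of the Gibbs–Thomson law.

**Proposition 4.1.** *For every smooth $Z$,*

$$\int B(F-\nabla h)\cdot Z=\int\Pi\operatorname{div}Z+\sigma\int\chi_\epsilon\operatorname{div}\Xi_Z+O(\hat{\mathcal E}+R).\tag{4.1}$$

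*Proof.* Write $G_1\simeq G_2$ when $\epsilon^{-1}\int(G_1-G_2)=O(\hat{\mathcal E}+R)$. Any term bounded pointwise by $C\hat e$ is $\simeq0$. By (3.8), so is $aI_l[\varphi]$ for each of the weights used below.

Test (3.5) with $Z$. The last term there contributes $O(R)$. Since $\nabla\Psi=-\sigma\nabla\chi_\epsilon$, it remains to prove

$$S:M\simeq\epsilon\,\Xi_Z\cdot\nabla\Psi .\tag{4.2}$$

Put $a=\xi\cdot M\xi$ and $\tilde a=\xi^\perp\cdot M\xi$.

*Step 1: we show that*

$$S:M-\epsilon\,\Xi_Z\cdot\nabla\Psi\simeq a\big(w\,\xi\cdot N_1-2sP\cdot N_2\big).\tag{4.3}$$

Since $M$ is symmetric and traceless,

$$S:M=P\cdot MP-Q\cdot MQ=\alpha^2P\cdot MP-2sP\cdot MN_2-N_2\cdot MN_2 .$$

Substituting $\alpha P=w\xi+N_1$ gives

$$\alpha^2P\cdot MP-\epsilon\,\Xi_Z\cdot\nabla\Psi=aw\,\xi\cdot N_1+N_1\cdot MN_1-a(1-|\xi|^2)W .$$

Next, $|\xi|^2M\xi=a\xi+\tilde a\xi^\perp$. Hence

$$MP=aP+\tilde aP^\perp+O\Big(\frac{|N_1|+w(1-|\xi|^2)}{\alpha}\Big).$$

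As $\alpha^{-2}\le CL$, it follows that

$$sP\cdot MN_2\simeq asP\cdot N_2-\tilde asP\cdot Q^\perp .$$

Here $sP\cdot Q^\perp=I_3[\varphi]$ for $\varphi(\rho)=-\int_\rho^1s(\lambda)\lambda^{-1}d\lambda$, so the last term is $\simeq0$. This proves (4.3).

*Step 2: we show that*

$$a\Big(w\,\xi\cdot N_1+\Big(\frac{z\rho b}{m}-s\Big)P\cdot N_2+z\rho^2gN_3\Big)\simeq0 .\tag{4.4}$$

We use the two weights of Lemma 2.1, which are suggested by a dilation of the planar layer. From $-\kappa^2\rho u=V'/2=ww'-\rho sb$ and $\rho g=sm$ we get

$$I_1[zm/\rho]=(zm)'|P|^2+\frac{zm}\rho|Q|^2+zmww'-z\rho^2gb,$$

$$I_2[zg]=z\rho^2gB-\Big(2zg+s-\frac{z\rho b}m\Big)P\cdot Q .$$

Add these, and insert $Q=sP+N_2$ and $B=b+N_3$. The bracket in the second line equals $(z\rho ms)'/\rho$, so the coefficient of $|P|^2$ becomes

$$(zm)'-s(zms)'=\alpha(zw)'=\alpha^2+\alpha zw' .$$

The sum is therefore

$$\alpha^2|P|^2+\frac{zw'}\alpha\big(\alpha^2|P|^2+W\big)+\Big(\frac{z\rho b}m-s\Big)P\cdot N_2+z\rho^2gN_3+\frac{zm}\rho|N_2|^2 .\tag{4.5}$$

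By (2.4) the last term is $O(\hat e)$. Furthermore $|zw'/\alpha|\le C\tilde L$, and

$$\alpha^2|P|^2+W=|N_1|^2+(1-|\xi|^2)W+2\alpha wP\cdot\xi .$$

Up to $O(\hat e)$, the second term of (4.5) thus equals

$$2zww'P\cdot\xi=(zW)'P\cdot\xi-\alpha wP\cdot\xi .$$

Since $|z|W\le Cw$, (3.12) gives

$$\epsilon^{-1}\int a(zW)'P\cdot\xi=-\int zW\operatorname{div}(a\xi)=O(\sqrt\epsilon).$$

Finally, $\alpha^2|P|^2-\alpha wP\cdot\xi=w\,\xi\cdot N_1+|N_1|^2$. As $a$ times (4.5) is $\simeq0$, we obtain (4.4).

*Step 3: we prove (4.2).* Subtract (4.4) from (4.3). By (2.1) and (2.2), what remains is

$$a\Big(-\frac{\rho\theta}mP\cdot N_2+m\theta'N_3\Big).$$

Here

$$\frac{\rho\theta}mP\cdot N_2=\rho\theta\,\xi\cdot N_2+\frac{\rho\theta}wN_1\cdot N_2,$$

$$m\theta'N_3=\theta'N_3P\cdot\xi+\frac{\theta'}\alpha N_3\big(w(1-|\xi|^2)-\xi\cdot N_1\big).$$

By Lemma 2.1, $\rho\theta/w$ and $\theta'/\alpha$ are bounded. So it is enough to show that

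$$a\big(\rho\theta\,\xi\cdot N_2-\theta'N_3P\cdot\xi\big)\simeq0 .$$

By (3.2) and (2.2), $\epsilon\nabla N_3+\rho N_2=-\epsilon^2(F-\nabla h)$. Testing this with $a\theta\xi$ gives

$$\frac1\epsilon\int a\big(\rho\theta\,\xi\cdot N_2-\theta'N_3P\cdot\xi\big)=\int\theta N_3\operatorname{div}(a\xi)-\epsilon\int a\theta\,\xi\cdot(F-\nabla h)=O(R).\qquad\square$$

The energy does not control $\Pi$ in $L^1$. We can nevertheless show that it is small on average in the superconducting phase. Let

$$\mathcal V=\int|\chi_\epsilon-\chi|\,|d|\,dx .$$

In coordinates centered at the center of $K_i$, let $\zeta_i=\zeta_0(x_1)\zeta_0(x_2)$. Here $\zeta_0$ is a fixed smooth function of integral $1$, chosen so that $\zeta_i$ is supported inside $K_i$.

**Lemma 4.2.** *There is $\delta_1>0$ such that, whenever $\mathcal E+\mathcal V\le\delta_1$,*

$$\Big|\int\Pi\zeta_i\Big|\le C\Big(\hat{\mathcal E}+R+\int_{K_i}|B|(1+|F|)\Big).\tag{4.6}$$

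*Proof.* On $K_i$ we have $\xi=0$, so $|S|+W+N_3^2\le C\hat e$ there. Let

$$\Sigma(x_1)=\int(\Pi+\epsilon^{-1}S_{11})\,\zeta_0(x_2)\,dx_2 .$$

By the first component of (3.5), the oscillation of $\Sigma$ across $K_i$ is bounded by the right-hand side of (4.6). It therefore suffices to find one $x_1$ with $|\Sigma(x_1)|\le C\hat{\mathcal E}$.

Suppose that a vertical segment of $K_i$ contains a point where $\rho<1/2$. Then either $\rho\le3/4$ on the whole segment, or $\rho$ runs from $1/2$ to $3/4$ along it. In both cases $\int(\chi_\epsilon+|\nabla\Psi|)\,dx_2\ge1/C$. By (3.10), the set of such $x_1$ has measure at most $C(\mathcal E+\mathcal V)$.

For small $\delta_1$ we thus have $\rho\ge1/2$ on at least half of the segments. On these, $|B^2-V|\le C(N_3^2+W)$. Averaging over them gives the required $x_1$. $\square$

## 5 Time-Dependent Analysis

Extend $p$ smoothly to $[0,T]\times\Omega$. We also need an extension of the velocity.

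**Lemma 5.1.** *There is a smooth vector field $X$ on $[0,T]\times\Omega$ with the following properties.*

*(i) $Y:=\mu X+\nabla(p-h)$ vanishes in $\Omega_n(t)$.*

*(ii) $\operatorname{div}X=\sum_ic_i(t)\zeta_i$ for smooth functions $c_i$.*

*(iii) The function $\Theta=\mu^2|X|^2-\mu X\cdot\nabla h-\mu\partial_tp-\sigma\operatorname{div}\Xi_X$ satisfies*

$$\Theta=0\ \text{ on }\Gamma(t),\qquad\int_{\Omega_n(t)}\Theta=\frac d{dt}\Big(\sigma|\Gamma|-\mu\int_{\Omega_n(t)}p\Big).\tag{5.1}$$

*Proof.* *Step 1: construction.* The function $\Delta(p-h)$ vanishes to infinite order on $\Gamma$. In the $i$-th component of $\{d>0\}$, choose $c_i$ so that $\Delta(p-h)+\mu c_i\zeta_i$ has mean zero.

On a smooth connected domain, the Bogovskii operator is a right inverse of the divergence that maps mean-zero functions in $H_0^l$ to $H_0^{l+1}$ for every $l$ [10, Section III.3]. It provides a field $Y$ with

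$$\operatorname{div}Y=\Delta(p-h)+\mu c_i\zeta_i$$

that vanishes to infinite order on $\Gamma$. Pulling the equation back to $t=0$ by a smooth family of diffeomorphisms makes $Y$ smooth in $t$. Extend $Y$ by zero. This gives (i) and (ii).

*Step 2: proof of (5.1).* On $\overline{\Omega_n}$, $X$ is locally the gradient of a harmonic function, and

$$\Theta=-\mu(\partial_tp+X\cdot\nabla p)-\sigma\operatorname{div}\Xi_X .$$

By (1.7) the flow of $X$ transports $\Gamma$. Let $\tau$ be the unit tangent, and put

$$a=n\cdot(\nabla X)n=-\tau\cdot(\nabla X)\tau,\qquad a_n=n\cdot\nabla^2X(n,n)=-n\cdot\nabla^2X(\tau,\tau).$$

On $\Gamma$ we have $\Xi_X\cdot n=a$, and $\frac d{dt}|\Gamma|=-\int_\Gamma a$. The second identity in (5.1) now follows from the transport theorem.

Along the flow, the curvature changes at the rate

$$\dot k=-n\cdot X_{\ell\ell}-2k\,\tau\cdot X_\ell=a_n+3ka,$$

where $\ell$ is arc length. On $\Gamma$ we also have $\nabla\xi=k\,\tau\otimes\tau$ and $\operatorname{div}M=0$. Hence

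$$\operatorname{div}\Xi_X=-2ka-(a_n+ka)=-\dot k .$$

Since $\mu p=\sigma k$ on $\Gamma$, we conclude that $\Theta=0$ there. $\square$

The excess energy controls $\mathcal V$ with a small constant, up to a weak norm. Let

$$\Phi=(1-\Delta)^{-1}(B-\mu\chi),\qquad\mathcal H=\tfrac12\|\Phi\|_{H^1}^2=\tfrac12\|B-\mu\chi\|_{H^{-1}}^2 .$$

**Lemma 5.2.** *For every $\eta>0$ there is $C_\eta$ such that*

$$\mathcal V\le\eta\,\mathcal E+C_\eta(\mathcal H+\sqrt\epsilon).\tag{5.2}$$

*Proof.* *Step 1: reduction to sets.* For a smooth set $G$ with outer normal $\nu$, let

$$e(G)=\int_{\partial G}(1-\xi\cdot\nu),\qquad v=1_G-\chi .$$

We claim that

$$\int|v||d|\le\eta\,e(G)+C_\eta\|v\|_{H^{-1}}^2 .\tag{5.3}$$

Granting this, apply it to $G_\lambda=\{\chi_\epsilon>\lambda\}$, which is smooth for almost every $\lambda\in(0,1)$, and integrate in $\lambda$. The left-hand side integrates to $\mathcal V$. By the coarea formula and (3.10), $\sigma\int_0^1e(G_\lambda)\,d\lambda\le\mathcal E$. Moreover,

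$$\int_0^1\|1_{G_\lambda}-\chi_\epsilon\|_2^2\,d\lambda=\int\chi_\epsilon(1-\chi_\epsilon)\le C\sqrt\epsilon .$$

With (3.12) this gives (5.2).

*Step 2: away from $\Gamma$.* Let $0<2\ell<r<r_0/2$. The length of $\partial G\cap\{|d|>r/2\}$ is at most $4r^{-2}e(G)$. Comparing $v$ with its mollification at scale $\ell$, we get

$$\int_{\{|d|>r\}}|v|=\int_{\{|d|>r\}}v^2\le C\ell r^{-2}e(G)+C_\ell\|v\|_{H^{-1}}^2 .\tag{5.4}$$

*Step 3: near $\Gamma$.* Use normal coordinates $(y,d)\in\Gamma\times(-2r,2r)$. Take a cutoff $0\le\zeta_r\le1$ supported in $(-2r,2r)$ and equal to $1$ on $[-r,r]$. Define the height

$$H(y)=\int v(y,d)\,\zeta_r(d)\,dd .$$

If $1_G(y,\cdot)$ is nonincreasing, then $\int_{-r}^r|v||d|\,dd\le H(y)^2/2$. Almost every other normal segment meets $\partial G$ at a point where $\xi\cdot\nu\le0$, so those $y$ form a set of measure at most $Ce(G)$. Hence

$$\int_{\{|d|<r\}}|v||d|\le C\|H\|_{L^2(\Gamma)}^2+Cr^2e(G).\tag{5.5}$$

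Divide $\Gamma$ into arcs $I$ of length comparable to $\ell$. Let $\partial_IG$ be the part of $\partial G$ in the tube over $I$, and let $e_I$ be its contribution to $e(G)$. The lateral sides of this tube are parallel to $\xi$, so the divergence theorem gives $|\partial_IG|\le e_I+C\ell$.

With $\tau=(\nabla d)^\perp$ we have $|\nu\cdot\tau|^2\le2(1-\xi\cdot\nu)$. Therefore

$$(\operatorname{osc}_IH)^2\le C\Big(\int_{\partial_IG}|\nu\cdot\tau|\Big)^2\le Ce_I(e_I+\ell).$$

Since $H$ is bounded, this implies $(\operatorname{osc}_IH)^2\le Ce_I$.

The average of $H$ against a smooth bump on $I$ is the integral of $v$ against a smooth function, so it is at most $C_{\ell,r}\|v\|_{H^{-1}}$. Summing over the arcs,

$$\|H\|_{L^2(\Gamma)}^2\le C\ell\,e(G)+C_{\ell,r}\|v\|_{H^{-1}}^2 .$$

Combine this with (5.4) and (5.5), choosing first $r$ and then $\ell$ small. This proves (5.3). $\square$

*Proof of Theorem 1.1.* Set $U=F-BX$ and

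$$\mathcal F=E_\epsilon-\sigma|\Gamma|-\int p\,(B-\mu\chi),\qquad\mathcal G=\mathcal F+\Lambda(\mathcal H+\sqrt\epsilon).$$

*Step 1: we show that, for a suitable constant $\Lambda$,*

$$\mathcal E+\mathcal V+\mathcal H+\sqrt\epsilon\le C\mathcal G .\tag{5.6}$$

We have $\mathcal E=E_\epsilon-\sigma\int\chi_\epsilon\operatorname{div}\xi$ and $|\Gamma|=\int\chi\operatorname{div}\xi$. By (3.12),

$$\mathcal F=\mathcal E+\int(\chi_\epsilon-\chi)(\sigma\operatorname{div}\xi-\mu p)+O(\sqrt\epsilon).$$

The function $\sigma\operatorname{div}\xi-\mu p$ vanishes on $\Gamma$ by (1.7). Hence $|\mathcal F-\mathcal E|\le C(\mathcal V+\sqrt\epsilon)$. Lemma 5.2 with small $\eta$ now gives (5.6) for large $\Lambda$, which we fix.

*Step 2: we show that*

$$\Lambda\frac{d\mathcal H}{dt}\le\frac14\|U\|_2^2+C\mathcal H .\tag{5.7}$$

Since $\partial_t\chi+\operatorname{div}(\chi X)=0$, (3.2) gives

$$\frac{d\mathcal H}{dt}=\int U\cdot\nabla\Phi+\int(\Phi-\Delta\Phi)X\cdot\nabla\Phi .$$

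After integration by parts, the last integral equals

$$\int\nabla\Phi\cdot(\nabla X)\nabla\Phi-\frac12\int(\Phi^2+|\nabla\Phi|^2)\operatorname{div}X ,$$

which is at most $C\mathcal H$. This proves (5.7).

*Step 3: we show that, as long as $\mathcal E+\mathcal V\le\delta_1$,*

$$\mathcal F(t)+\frac34\int_0^t\|U\|_2^2\le\mathcal F(0)+C\sqrt\epsilon+C\int_0^t(\hat{\mathcal E}+\mathcal V).\tag{5.8}$$

By (3.4), (3.2) and Lemma 5.1,

$$\frac{d\mathcal F}{dt}\le-\|F\|_2^2+\int F\cdot(\mu X-Y)-\int B\,\partial_tp-\int\chi\Theta .$$

By (3.13) we may multiply the integrand of the second term by $B/\mu$, at a total cost $O(\sqrt\epsilon)$ after integration in time. Observe that

$$-|F|^2+BF\cdot X=-|U|^2+B^2|X|^2-BF\cdot X .$$

Apply Proposition 4.1 with $Z=X$ to the last term. Then use (3.12) to replace $B$ by $\mu\chi_\epsilon$ and $B^2$ by $\mu^2\chi_\epsilon$ in the terms that have smooth coefficients. We obtain

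$$\mathcal F(t)-\mathcal F(0)\le\int_0^t\Big(-\|U\|_2^2+\int(\chi_\epsilon-\chi)\Theta-\frac1\mu\int BF\cdot Y-\int\Pi\operatorname{div}X+C\hat{\mathcal E}\Big)+C\sqrt\epsilon .$$

By (5.1), $|\Theta|\le C|d|$, so the term containing $\Theta$ is at most $C\mathcal V$.

Both $|Y|$ and the indicator functions of the squares $K_i$ are bounded by $C(1-\chi)|d|$. Using $F=U+BX$, Young's inequality and (3.12), we get for every $\eta>0$

$$\int|B|(1+|F|)(1-\chi)|d|\le\eta\|U\|_2^2+C_\eta(\mathcal V+\sqrt\epsilon).\tag{5.9}$$

This bounds the term containing $Y$. Together with Lemmas 4.2 and 5.1(ii), it also bounds the term containing $\Pi$. Taking $\eta$ small gives (5.8).

*Step 4: conclusion.* By (1.8), $\mathcal G(0)\le C\sqrt\delta$. By (5.6) there is $g_0\in(0,1)$ such that $\mathcal G\le g_0$ implies $\mathcal E+\mathcal V\le\delta_1$.

On any interval $[0,t]$ on which $\mathcal G\le g_0$, combine (5.6)–(5.8) with (3.15) for $y=\mathcal G$. This gives

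$$\mathcal G(t)+\frac12\int_0^t\|U\|_2^2\le C\sqrt\delta+C\int_0^t\mathcal G\log\frac e{\mathcal G}.$$

The function $y\log(e/y)$ is increasing on $(0,1]$. Comparison with the equation $\dot y=Cy\log(e/y)$ therefore bounds the left-hand side by

$$e\,(C\sqrt\delta)^{\exp(-CT)} .$$

If $\delta_0$ is small, this number is less than $g_0$. Since $\mathcal G$ is continuous, the bound holds on all of $[0,T]$.

Splitting $\Omega$ at $|d|=\sqrt{\mathcal V}$ gives $\|\chi_\epsilon-\chi\|_1\le C\sqrt{\mathcal V}$. With (2.6) and (3.12), this controls the first two terms of (1.9). The other two follow from

$$E_\epsilon-\sigma|\Gamma|=\mathcal E+\sigma\int(\chi_\epsilon-\chi)\operatorname{div}\xi,\qquad F+\chi\nabla(p-h)=U+(B-\mu\chi)X .\qquad\square$$

*Proof of Theorem 1.2.* After decreasing $\beta$, the preceding proof and (3.15) give $\int_0^T(\hat{\mathcal E}+R)\le C\delta^\beta$. By Lemma 4.2 and (5.9), also $\int_0^T|\int\Pi\zeta_1|\le C\delta^\beta$.

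Choose a smooth $Z$ with

$$\operatorname{div}Z=a-\Big(\int a\,dx\Big)\zeta_1 .$$

Integrating (4.1) in time and using (1.9), we find

$$\int_0^T\!\!\int\Pi a=\int_0^T\Big(-\mu\int_{\Omega_n}\nabla p\cdot Z-\sigma\int_\Gamma\Xi_Z\cdot n\Big)dt+O(\delta^\beta).$$

On $\Gamma$ we have $\operatorname{div}Z=0$, and so

$$\int_\Gamma\Xi_Z\cdot n=-\int_\Gamma\tau\cdot(\nabla Z)\tau=-\int_\Gamma k\,Z\cdot n .$$

Since $\mu p=\sigma k$, the boundary terms cancel after an integration by parts. Thus

$$\int_0^T\!\!\int\Pi a=\mu\int_0^T\!\!\int pa+O(\delta^\beta).$$

Finally,

$$\mu(B-\mu u)-\epsilon\Pi=\mu\rho^2B-\mu^2\rho^2u-\tfrac12(B-\mu u)^2 .$$

On the support of $a$ we have $1-|\xi|\ge1/C$, hence $|P|^2+|Q|^2+(B-\mu u)^2\le C\hat e$ there. By (3.8) with $\varphi=1$ and $l=1,2$, the integrals of $a\rho^2u$ and $a\rho^2B$ are $O(\epsilon(\hat{\mathcal E}+R))$. Dividing by $\epsilon$ and integrating in time gives (1.10). $\square$

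*Proof of Proposition 1.3.* The first integral of (1.5) and an integration by parts show that

$$\frac12\int_{\mathbb R}\big(f_z^2+f^2g^2+g_z^2+\mu^2(1-f^2)^2+2\mu g_z\big)\,dz=\sigma .$$

For large $l$, modify $(f,g)$ smoothly outside $[1-l,l-1]$ so that $(f,g_z)=(0,-\mu)$ for $z\le-l$ and $(f,g)=(1,0)$ for $z\ge l$. By the decay found in Lemma 2.1, this can be done with $0\le f\le1$ and with a change in the above integral that tends to $0$ as $l\to\infty$.

On $\{d>-(l+1)\epsilon\}$ set

$$\psi=(1-\epsilon)f(d/\epsilon),\qquad A=-\epsilon g(d/\epsilon)(\nabla d)^\perp .$$

There $B=-g_z(d/\epsilon)+O_l(\epsilon)$.

In each component of $\{d<-l\epsilon\}$ put $\psi=0$, and continue $A$ as a connection with curvature $\mu+O_l(\epsilon)$. The only obstruction is that the flux through the component is prescribed modulo $2\pi\epsilon^2$. It is removed by changing the curvature by $O(\epsilon^2)$.

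For fixed $l$, as $\epsilon\to0$, we have $B\to\mu\chi$ in $L^2$, and $E_\epsilon$ tends to $|\Gamma(0)|$ times the modified integral. Letting $l\to\infty$ slowly completes the proof. $\square$

## References

[1] E. Acerbi, N. Fusco and M. Morini, *Minimality via second variation for a nonlocal isoperimetric problem*, Comm. Math. Phys. 322 (2013).

[2] N. Alikakos, P. Bates and X. Chen, *Convergence of the Cahn–Hilliard equation to the Hele-Shaw model*, Arch. Rational Mech. Anal. 128 (1994).

[3] Y. Almog, B. Helffer and X.-B. Pan, *Mixed normal-superconducting states in the presence of strong electric currents*, arXiv:1505.06327.

[4] J. Avron, I. Herbst and B. Simon, *Schrödinger operators with magnetic fields. I. General interactions*, Duke Math. J. 45 (1978).

[5] E. B. Bogomol'nyi, *The stability of classical solutions*, Soviet J. Nuclear Phys. 24 (1976).

[6] L. Bronsard and B. Stoth, *The Ginzburg–Landau equations of superconductivity and the one-phase Stefan problem*, Ann. Inst. H. Poincaré Anal. Non Linéaire 15 (1998), 371–397.

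[7] S. J. Chapman, *Asymptotic analysis of the Ginzburg–Landau model of superconductivity: reduction to a free boundary model*, Quart. Appl. Math. 53 (1995).

[8] S. J. Chapman, S. D. Howison, J. B. McLeod and J. R. Ockendon, *Normal/superconducting transitions in Landau–Ginzburg theory*, Proc. Roy. Soc. Edinburgh Sect. A 119 (1991).

[9] S. J. Chapman, S. D. Howison and J. R. Ockendon, *Macroscopic models for superconductivity*, SIAM Rev. 34 (1992).

[10] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[11] S. Conti, M. Goldman, F. Otto and S. Serfaty, *A branched transport limit of the Ginzburg–Landau functional*, J. Éc. polytech. Math. 5 (2018).

[12] A. Cosenza, M. Goldman and A. Zilio, *A Γ-convergence result for 2D type-I superconductors*, arXiv:2504.19587.

[13] A. T. Dorsey, *Dynamics of interfaces in superconductors*, Ann. Physics 233 (1994).

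[14] A. T. Dorsey and R. E. Goldstein, *The shapes of flux domains in the intermediate state of type-I superconductors*, Phys. Rev. B 57 (1998).

[15] J. Escher and G. Simonett, *Classical solutions for Hele-Shaw models with surface tension*, Adv. Differential Equations 2 (1997).

[16] J. Fischer, S. Hensel, T. Laux and T. M. Simon, *A weak-strong uniqueness principle for the Mullins–Sekerka equation*, preprint, 2024.

[17] J. Fischer, T. Laux and T. M. Simon, *Convergence rates of the Allen–Cahn equation to mean curvature flow: a short proof based on relative entropies*, SIAM J. Math. Anal. 52 (2020).

[18] R. L. Jerrard and D. Smets, *On the motion of a curve by its binormal curvature*, J. Eur. Math. Soc. 17 (2015).

[19] J. B. Keller, *Propagation of a magnetic field into a superconductor*, Phys. Rev. 111 (1958).

[20] S. Serfaty, *Mean field limit for Coulomb-type flows*, Duke Math. J. 169 (2020).
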